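# Exact asymptotics of the Ricci flow on nilmanifolds and almost flat manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine every left-invariant Ricci flow on every nilpotent Lie group up to a factor $1+o(1)$. We then show that the Ricci flow of any sufficiently almost flat metric, with no symmetry assumed, approaches a single locally homogeneous solution faster than any power of $t$. This gives exact diameter asymptotics and a unique flat limit after normalizing the diameter. Iterated logarithms of every depth occur in the diameter.

## 1. Introduction

Let $N$ be a simply connected nilpotent Lie group of dimension $n$, with Lie algebra $\mathfrak n$. Payne [P, Theorem 4.2] solved the Ricci flow of a nilsoliton that has a stably Ricci-diagonal basis, that is, a basis in which all diagonal metrics have diagonal Ricci tensor. The metric coefficients are
$$q_j(t)=q_j(0)(1-2\beta t)^{r_j/\beta},$$
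where $r_j$ are the Ricci eigenvalues and $\beta$ is the soliton constant. The normalized metric collapses onto the lowest Ricci eigenspace. Payne also expressed the hope that homogeneous metrics attract the Ricci flow.

### Best previous results

* Lauret [L2] proved that every nonflat left-invariant flow on $N$ converges to a nilsoliton after rescaling and time-dependent diffeomorphisms.
* Haiden, Katzarkov, Kontsevich and Pandit [HKKP] discovered iterated logarithms in gradient flows for quiver representations. Ibáñez Núñez [IN] constructed a general filtration, defined over the ground field, and conjectured that it governs moment map flows. Lam [Lam, Theorems 1.3–1.5] proved this for complex reductive groups, with an $O(1)$ error. Applied to complexified Lie brackets, his theorem describes left-invariant Ricci flows up to a bounded error.
* Guzhvina [Gu] proved that sufficiently almost flat metrics have immortal Ricci flows with $|\sec|\operatorname{diam}^2\to0$. Flat metrics are stable by [GIK].
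* Lott [Lo] proved that every immortal Ricci flow on a closed Nil 3-manifold has diameter $o(\sqrt t)$, and that its lift blows down to the Nil soliton.

### Results

Put $\ell_1(t)=t$, $\ell_{j+1}=\log \ell_j$, and $\ell^a=\ell_1^{a_1}\cdots\ell_k^{a_k}$ for $a\in\mathbb Q^k$. For families of metrics, $g\sim g'$ means $\sup|g-g'|_{g'}\to0$ as $t\to\infty$.

**Theorem A.** *Suppose $\mathfrak n$ is defined over a subfield $\mathbb F\subseteq\mathbb R$. There are $k\le n$ and a vector space decomposition $\mathfrak n=\bigoplus_a\mathfrak n_a$ over $\mathbb F$, indexed by finitely many $a\in\mathbb Q^k$ with $a_1<1$, such that every left-invariant Ricci flow on $N$ satisfies*
$$g(t)\sim\bigoplus_a \ell^a(t)\,q_a \tag{1}$$
*for some inner products $q_a$ on $\mathfrak n_a$. Only the $q_a$ depend on the initial metric.*

**Theorem B.** *There are $\varepsilon,\delta>0$, depending only on $n$, with the following property. Let $g_0$ be a smooth metric on a compact nilmanifold $M=\Gamma\backslash N$. Suppose some left-invariant metric $\bar g_0$ satisfies*
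$$|\operatorname{scal}(\bar g_0)|\operatorname{diam}(M,\bar g_0)^2\le\varepsilon^2,\qquad |g_0-\bar g_0|_{\bar g_0}\le\varepsilon .$$
*Then the Ricci flow $g(t)$ of $g_0$ is immortal. There are a time-independent diffeomorphism $\varphi$ and a left-invariant Ricci flow $\hat g(t)$, defined for large $t$, such that for every $m$*
$$\|\varphi^*g(t)-\hat g(t)\|_{C^m(\hat g(t))}=O(e^{-t^\delta}).$$
*In particular, $\varphi^*g(t)$ satisfies (1).*

*Let $a^*$ be the lexicographically largest exponent in (1). Then $(M,\ell^{-a^*}g(t))$ converges in the Gromov–Hausdorff sense to a flat torus of dimension $\dim\mathfrak n_{a^*}$, and $\operatorname{diam}(M,g(t))\sim C\ell^{a^*/2}$ with $C>0$.*

By Lemma 4 below, every left-invariant flow eventually meets the hypothesis. So the conclusion holds on a smooth neighbourhood of the set of all left-invariant metrics. This confirms Payne's hope for compact nilmanifolds.

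**Corollary C.** *The conclusions of Theorem B hold, with $\hat g$ locally homogeneous and the torus replaced by a finite isometric quotient of it, for:*

1. *every closed $n$-manifold with $|\sec|\operatorname{diam}^2\le\varepsilon'(n)$;*
2. *every immortal Ricci flow on a closed Nil 3-manifold. Here $\operatorname{diam}\sim Ct^{1/6}$, and $t^{-1/3}g(t)$ converges to a flat 2-orbifold.*

**Theorem D.** *For every $k\ge1$ there is a compact two-step nilmanifold on which all left-invariant flows, and all flows in Theorem B, satisfy*
$$\operatorname{diam}\sim C\,t^{1/(2^{k+1}+4)}\,\big(\log t\cdot\log\log t\cdots\ell_{k+1}(t)\big)^{1/4}.$$

Theorem A improves the bounded error obtainable from [Lam] to convergence. Theorem B identifies the flow itself in the setting of [Gu]. Corollary C(2), which takes the preprint [Lo] as input, replaces Lott's $o(\sqrt t)$ by the exact rate. Theorem D shows that no fixed number of logarithms suffices, even for the diameter.

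The idea of iterating a slice reduction and a logarithmic time change comes from [HKKP, IN, Lam]. Comparison with invariant flows appears in [Gu], and fast decay of non-invariant modes along short orbits is used in [Lo].

## 2. Convex gradient flows

Let $G\subseteq GL_n$ be a connected reductive real algebraic group. Let $G^+$ be the identity component of $G(\mathbb R)$, with Lie algebra $\mathfrak g$, and let $V$ be a real algebraic representation.

A *Euclidean structure* consists of an inner product $o$ on $\mathbb R^n$ and one on $V$, such that $\mathfrak g$ is closed under transposition and $X^T$ acts on $V$ as the adjoint of $X$. All pairs $(G,V)$ below have such a structure. Let $\mathfrak p$ be the space of symmetric elements of $\mathfrak g$, with $|X|^2=\operatorname{tr}X^2$.

Write $[h]=o(h\,\cdot,h\,\cdot)$. Then $\mathcal X=\{[h]:h\in G^+\}$ is a Hadamard manifold. Its geodesics are $r\mapsto[e^{rX}h]$ with $X\in\mathfrak p$, and they have speed $|X|$. The right action $[h]c=[hc]$ is isometric.

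Fix $v\in V$. Define $f:\mathcal X\to\mathbb R$ and the moment map $m:V\to\mathfrak p$ by
$$f([h])=\tfrac12|hv|^2,\qquad \operatorname{tr}(m(y)X)=\langle Xy,y\rangle\quad(X\in\mathfrak g).$$
A *trajectory* is a negative gradient curve of $f$ on a half-line $[t_0,\infty)$. Gradient curves exist for all forward time, since $|hv|$ decreases and controls their speed. The *defect* of a curve $\gamma=[h]$ is
$$e(t)=|\gamma'+\nabla f|=|\operatorname{sym}(h'h^{-1})+m(hv)|.$$

*Rebasing* by $c\in G^+$ means replacing $o$ by $[c]$ and the norm on $V$ by $|c\,\cdot|$. This gives another Euclidean structure with the same $\mathcal X$, $f$ and trajectories.

The main example is $G=GL_n$ and $V=\Lambda^2(\mathbb R^n)^*\otimes\mathbb R^n$, with $|\mu|^2=\frac14\sum_{i,j,l}(\mu_{ij}^l)^2$. For a nilpotent bracket $\mu$ one has $m(\mu)=\operatorname{Ric}_\mu$ and $|\mu|^2=-\operatorname{scal}_\mu$. The trajectories for $v=\mu$ are exactly the left-invariant Ricci flows [L2].

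**Lemma 1.** *Let $\gamma_1=[h]$ and $\gamma_2=[e^Xh]$, with $X(t)\in\mathfrak p$, have defects $e_1,e_2$. Their distance $d=|X|$ satisfies*
$$\Big|\tfrac12(d^2)'+2\int_0^1|e^{rX}Xhv|^2\,dr\Big|\le d\,(e_1+e_2). \tag{2}$$
*In particular, $d(t)\le d(T)+\int_T^t(e_1+e_2)$ for $t\ge T$. If both defects are integrable, then $X$ is bounded and $\int^\infty|Xhv|^2dt<\infty$.*

*Proof.* Let $\phi(r)=f([e^{rX}h])$. By the first variation formula, $\frac12(d^2)'$ differs from $\phi'(0)-\phi'(1)$ by at most $d(e_1+e_2)$. Since $\phi''=2|e^{rX}Xhv|^2$, we get (2). The rest follows by integration. ∎

**Definition.** A *gauge* for $(G,V,v)$ is a curve
$$\Phi(t)=\ell_1^{-A_1/2}\cdots\ell_k^{-A_k/2}\,U,\qquad U\in G^+,$$
with the following properties.

* The $A_j\in\mathfrak g$ are nonzero, commute, are diagonalizable over $\mathbb R$, and satisfy $\operatorname{tr}A_iA_j=0$ for $i\neq j$. Hence $k\le n$.
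* $\Phi(t)v=O(t^{-1/2})$.
* For every Euclidean structure and every trajectory $\gamma$, the curve $\gamma(t)\Phi(t)^{-1}$ converges to an inner product for which all $A_j$ are symmetric.

If $v=0$, then $\Phi=1$ is a gauge.

## 3. The reduction step

Call $(A,w)\in\mathfrak g\times V$ *critical* if $Aw=w\ne0$ and every Euclidean structure can be rebased so that $m(w)=A/2$.

For a critical pair, let $V_1$ be the $1$-eigenspace of $A$, and let $V_{>1}$ be the sum of the higher eigenspaces. Let $\mathfrak l$ be the centralizer of $A$ in $\mathfrak g$. Let $H$ be the identity component of the common stabilizer of $A$ and $w$, so that $\mathfrak h=\{X\in\mathfrak l:Xw=0\}$.

After rebasing, $\operatorname{tr}(AZ)=2\langle Zw,w\rangle$ for all $Z\in\mathfrak g$. This has three consequences.

**(i)** $\operatorname{tr}(AX)=0$ for $X\in\mathfrak h$. In particular $A\notin\mathfrak h$, so $\dim H<\dim G$.

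**(ii)** For $X\in\mathfrak h$ we have $2|X^Tw|^2=\operatorname{tr}(A[X,X^T])=0$. So $\mathfrak h$ is closed under transposition, and $H$ is reductive.

**(iii)** If $X\in\mathfrak p$ and $Xw=0$, then $\operatorname{tr}([A,X]Z)=2\langle[X,Z]w,w\rangle=0$ for all $Z\in\mathfrak g$. So $X\in\mathfrak h$.

**Proposition 2.** *Let $(A,w)$ be critical, and let $S\subseteq V_1$ be an $H$-invariant subspace with $S\cap\mathfrak lw=0$. Let $v=w+x+r$ with $x\in S$ and $r\in V_{>1}$. If $\Psi$ is a gauge for $(H,S,x)$, then $\Phi(t)=\Psi(\log t)\,t^{-A/2}$ is a gauge for $(G,V,v)$.*

*Proof.* Since $H$ centralizes $A$ and (i) holds, $\Phi$ has the required form. Put $s=\log t$. The norm of $\Psi(s)$ on $V$ grows at most polynomially in $s$, so $\sqrt t\,\Phi v\to w$. It remains to prove convergence.

Fix a Euclidean structure, rebased so that $m(w)=A/2$. For $y\in S$ write
$$y=y^\perp+Y(y)w,$$
where $y^\perp\perp\mathfrak lw$ and $Y:S\to\mathfrak l$ is linear. The map $y\mapsto y^\perp$ is injective, and it is $H$-equivariant by (ii). Hence $o$ and the norm $|y^\perp|$ form a Euclidean structure for $(H,S)$. Let $m_H$ be its moment map.

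*Step 1: a normal form.* We construct a smooth map $\sigma:S\to G^+$, whose values commute with $A$, such that $\sigma(0)=1$ and
$$m\big(\sigma(y)(w+y)\big)=\tfrac12A+m_H(y)+O(|y|^3). \tag{3}$$

We have $e^{-Y(y)}(w+y)=w+y^\perp+z(y)$ with $z=O(|y|^2)$. Let $\mathfrak q$ be the orthogonal complement of $\mathfrak h\cap\mathfrak p$ in $\mathfrak l\cap\mathfrak p$. The form $\langle Xw,X'w\rangle$ is positive definite on $\mathfrak q$. So there is a unique $\xi(y)\in\mathfrak q$ with
$$2\langle Xw,z+\xi w\rangle+\langle Xy^\perp,y^\perp\rangle=0\qquad\text{for all }X\in\mathfrak q.$$
It is smooth in $y$ and is $O(|y|^2)$. Put $\sigma=e^\xi e^{-Y}$.

The left side of (3) lies in $\mathfrak l\cap\mathfrak p$, because $\sigma(w+y)\in V_1$. Its pairing with $X\in\mathfrak l\cap\mathfrak p$ is
$$\langle Xw,w\rangle+2\langle Xw,z+\xi w\rangle+\langle Xy^\perp,y^\perp\rangle+O(|y|^3).$$
Taking $X\in\mathfrak q$ and $X\in\mathfrak h\cap\mathfrak p$ in turn gives (3).

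*Step 2: lifting trajectories.* Let $b(s)\in H^+$ solve $\dot bb^{-1}=-m_H(bx)$, where the dot is $d/ds$. Put
$$y=bx,\qquad h_b(t)=\sigma(y(s))\,b(s)\,t^{-A/2}.$$
Since $\Psi$ is a gauge, $d([b],[\Psi])\le R$ on a half-line, for some $R$. The constants in this step depend on $b$ only through $R$.

The element $b\Psi^{-1}$ stays in a compact set. Hence $y=O(s^{-1/2})$ and $\dot y=-m_H(y)y=O(s^{-3/2})$. Therefore
$$t\,h_b'h_b^{-1}=-\tfrac12A-m_H(y)+O(s^{-3/2}),$$
$$\sqrt t\,h_bv=\sigma(y)(w+y)+O(s^Ce^{-cs})\qquad(c>0).$$
By (3), the defect of $[h_b]$ is at most
$$C_R\,t^{-1}(\log t)^{-3/2}, \tag{4}$$
which is integrable.

Moreover, $[h_b]\Phi^{-1}=[\sigma(y)b\Psi^{-1}]$ converges to $\lim[b\Psi^{-1}]$. The generators of $\Psi$ are symmetric for this limit. So is $A$, because the limit has the form $[c]$ with $c\in H^+$.

*Step 3: every trajectory is approximated by lifts.* Let $\gamma$ be a trajectory for $v$. Fix one $b$ as above and write $\gamma=[e^{X}h_b]$ with $X(t)\in\mathfrak p$. By Lemma 1, $X$ is bounded and $\int^\infty|Xh_bv|^2dt<\infty$.

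Since $\int^\infty dt/t=\infty$, there are $t_i\to\infty$ along which $\sqrt t\,Xh_bv\to0$ and $X$ converges to some $X_\infty$. As $\sqrt t\,h_bv\to w$, we get $X_\infty w=0$. By (iii), $X_\infty\in\mathfrak h$.

Let $s_i=\log t_i$. Let $b_i$ solve the equation of Step 2 on $[s_i,\infty)$, with $b_i(s_i)=e^{X_\infty}b(s_i)$. By Lemma 1 for $H$, we have $d([b_i],[b])\le|X_\infty|$ there. So (4) holds for $h_{b_i}$ on $[t_i,\infty)$, uniformly in $i$. At time $t_i$,
$$d(\gamma,[h_{b_i}])=d\big([e^{X(t_i)}\sigma(bx)],\,[\sigma(b_ix)e^{X_\infty}]\big)\longrightarrow0.$$
Lemma 1 and (4) now give
$$\sup_{t\ge t_i}d\big(\gamma\Phi^{-1},[h_{b_i}]\Phi^{-1}\big)\longrightarrow0\qquad(i\to\infty).$$
Each $[h_{b_i}]\Phi^{-1}$ converges as $t\to\infty$. Hence $\gamma\Phi^{-1}$ is Cauchy, and its limit is the limit of their limits. Symmetry of the generators is a closed condition. ∎

## 4. Proof of Theorem A

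We use three classical facts. In them, $G$, $V$ and $v$ are defined over $\mathbb F\subseteq\mathbb R$, and orbit closures are taken over $\mathbb C$.

**(F1)** [Ke, Theorem 4.2], [Ne, Theorem 9.3]. Suppose $v\neq0$ and $0\in\overline{Gv}$. Kempf's optimal cocharacter for the trace form can be chosen over $\mathbb F$. Let $A$ be the positive rational multiple of its generator for which $v\in v_1+V_{>1}$ with $0\ne v_1\in V_1$. Let $L'$ be the connected reductive $\mathbb F$-group with Lie algebra $\mathfrak l'=\{X\in\mathfrak l:\operatorname{tr}AX=0\}$. Then $0\notin\overline{L'v_1}$.

**(F2)** [Ke, Corollary 4.3]. For every $v$ there is a cocharacter $\nu$ over $\mathbb F$, possibly trivial, such that $\lim_{z\to0}\nu(z)v$ exists and has a closed orbit.

**(F3)** [BH, Proposition 2.3]. If the complex orbit of a real vector is closed, so is its $G^+$-orbit.

**Proposition 3.** *If $G,V,v$ are defined over $\mathbb F$ and $0\in\overline{Gv}$, then there is a gauge with $U$ and all $A_j$ defined over $\mathbb F$, and with all eigenvalues of the $A_j$ rational.*

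*Proof.* We induct on $\dim G$ and may assume $v\ne0$. Take $A,v_1,L'$ from (F1). Apply (F2) to $(L',v_1)$, obtaining $\nu$ and $w=\lim\nu(z)v_1\neq0$.

We claim that $(A,w)$ is critical. A real-diagonalizable element of $\mathfrak g$ is $G^+$-conjugate into $\mathfrak p$, so we can rebase to make $A$ symmetric. By (F3), we can then rebase within $L'^+$ so that $w$ has minimal norm in $L'^+w$.

The functionals $\langle Xw,w\rangle$ and $\operatorname{tr}AX$ now both vanish on $\mathfrak l'$ and on the eigenspaces of $\operatorname{ad}A$ with nonzero eigenvalue. Both are positive at $X=A$. Rebasing by a suitable $e^{\tau A}$ therefore gives $m(w)=A/2$, which proves the claim.

The reductive group $H$ is defined over $\mathbb F$ and contains $\nu$. Choose an $H$-invariant complement $S$ of $\mathfrak lw$ in $V_1$, defined over $\mathbb F$.

The vector $v_1-w$ has only positive $\nu$-weights. We move its components into $S$, one weight at a time in increasing order. Write the component of weight $j$ as $Yw+y$, where $Y\in\mathfrak l$ and $y\in S$ have weight $j$ and are defined over $\mathbb F$. Applying the unipotent element $e^{-Y}$ replaces this component by $y$ and leaves the lower weights unchanged.

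After finitely many steps we obtain $U_1\in G(\mathbb F)\cap G^+$, commuting with $A$, such that
$$U_1v=w+x+r,\qquad x\in S,\quad r\in V_{>1},\quad \lim_{z\to0}\nu(z)x=0.$$
By (i) and induction, $(H,S,x)$ has a gauge $\Psi$ of the required kind. By Proposition 2, $\Psi(\log t)t^{-A/2}U_1$ is a gauge for $v$. ∎

*Proof of Theorem A.* In the abelian case take $k=1$ and $a=0$. Otherwise apply Proposition 3 to the bracket $\mu$. Scalar matrices show that $0\in\overline{GL_n\mu}$.

Let $\mathfrak n_a$ be the image under $U^{-1}$ of the joint eigenspace on which $A_j=-a_j$ for all $j$. We have $g(t)\sim q_\infty(\Phi\,\cdot,\Phi\,\cdot)$, where the joint eigenspaces are $q_\infty$-orthogonal. This is (1).

The vector $w$ of the first step lies in $\overline{GL_n\mu}$, so it is a nilpotent bracket. Since $I$ acts on brackets by $-1$, the matrix $A_1+I$ is a derivation of $w$. Also
$$\operatorname{Ric}_w=-\tfrac12I+\tfrac12(A_1+I).$$
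So $w$ is a nilsoliton. The derivation of a nilsoliton is positive definite [He, L1], which gives $a_1<1$. ∎

The exponents and their multiplicities can be read off from any one solution, since in the lexicographic order
$$\{X:|X|^2_{g(t)}=O(\ell^a)\}=\bigoplus_{a'\le a}\mathfrak n_{a'}. \tag{5}$$
In particular, on a group carrying one of Payne's solitons, her exponents $r_j/\beta$ govern every left-invariant flow.

## 5. Proof of Theorem B

**Lemma 4.** *There are $C>0$ and $\delta\in(0,\frac12)$, depending only on $n$, such that every left-invariant flow with $|\mu|^2_{\bar g(0)}\le n$ satisfies*
$$|\mu|^2_{\bar g(t)}\le\frac n{1+t},\qquad \bar g(t)\le C(1+t)^{1-2\delta}\,\bar g(0).$$

*Proof.* The first bound follows from $(|\mu|^2)'=-2|\operatorname{Ric}|^2\le-\frac2n|\mu|^4$.

The metrics $\tilde g_s=e^{-s}\bar g(e^s-1)$ solve an autonomous equation, which by the first bound preserves the condition $|\mu|^2\le n$. The nilpotent brackets on Euclidean $\mathbb R^n$ satisfying this condition form a compact set.

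Since $a_1<1$ in Theorem A, each such bracket has a time $s\ge1$ with $\tilde g_s<\frac12\tilde g_0$. This condition is open in the bracket, so these times can be chosen in a fixed interval $[1,s_*]$. Iterating, and using $|\partial_s\tilde g|_{\tilde g}\le C$ in between, gives $\tilde g_s\le Ce^{-2\delta s}\tilde g_0$. ∎

### The equation

A basis $e_1,\dots,e_n$ of $\mathfrak n$ frames $M$. We regard tensors as matrix-valued functions and write $\partial u=(e_au)_a$. Integrals over $M$ use the Haar probability measure, for which the $e_a$ are divergence free.

Let $\nabla^0$ be the torsion-free connection with $\nabla^0_XY=\frac12[X,Y]$ for $X,Y\in\mathfrak n$. Put $W(g)=\operatorname{tr}_g(\nabla^g-\nabla^0)$. If $g$ is left-invariant, then $g(W,X)=\operatorname{tr}\operatorname{ad}X=0$, so $W(g)=0$.

In Steps 1–5, $g(t)$ denotes the solution of the Ricci–DeTurck equation $\partial_tg=-2\operatorname{Rc}(g)+\mathcal L_Wg$ with $g(0)=g_0$. In the frame, this equation reads
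$$\partial_tg=g^{ab}e_ae_bg+\partial g*\partial g+\mu*\partial g+\mathcal R(g). \tag{6}$$
Here $*$ denotes a bilinear expression whose coefficients are universal smooth functions of the matrix $g$. The term $\mathcal R(g)=\mu*\mu$ at a point $p$ is $-2$ times the Ricci form of the left-invariant metric with matrix $g(p)$.

To verify (6), note that by Koszul's formula the connection coefficients are linear in $(\partial g,\mu)$. The principal part is DeTurck's, and commuting two derivatives produces a term $\mu*\partial g$. The term without derivatives is identified by taking $g$ constant.

Rescale so that $\operatorname{diam}\bar g_0=\varepsilon$. Then $|\mu|_{\bar g_0}\le1$. Let $\bar g(t)$ be the Ricci flow of $\bar g_0$; it also solves (6). Norms are taken with respect to $\bar g(t)$, and $\|\cdot\|$ is the $L^2$ norm. The time dependence of a squared norm contributes only a factor $O(|\mu|^2)$ times that squared norm. By Lemma 4, $D=\operatorname{diam}\bar g(t)$ satisfies
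$$D\le C\varepsilon(1+t)^{1/2-\delta},\qquad |\mu|D\le C\varepsilon. \tag{7}$$

Put $z=g-\bar g$ and $\square=\partial_t-g^{ab}e_ae_b$. Fix $\eta=\eta(n)$ small enough to absorb the terms with a factor $\eta$ below, and then take $\varepsilon\ll\eta$. Let $[0,T)$ be the maximal interval on which $g$ exists and $|z|<\eta$. Constants in Steps 1–3 depend only on $n$ and the order of differentiation.

### Step 1: pointwise estimates

Since $\partial z=\partial g$, equation (6) and its first derivative give
$$\square|z|^2\le-|\partial g|^2+C|\mu|^2|z|^2,$$
$$\square|\partial g|^2\le-|\partial^2g|^2+C(|\partial g|^4+|\mu|^4).$$
By the first inequality and the maximum principle,
$$|z|\le C\varepsilon\qquad\text{for }t\le1,\ t<T. \tag{8}$$

Following Shi [Sh], put $B=(\eta+|z|^2)|\partial g|^2$. The cross term in $\square B$ is at most
$$C\eta|\partial g|^2|\partial^2g|\le\eta|\partial^2g|^2+C\eta|\partial g|^4.$$
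Hence
$$\square B\le-\tfrac12|\partial g|^4+C|\mu|^4\le-B^2+Ct^{-2},$$
and so $B\le C/t$.

Shi's induction handles the higher derivatives. One rescales $[t/2,t]$ to unit length and applies the same argument to $(\Lambda+|\partial^{m-1}g|^2)|\partial^mg|^2$ with $\Lambda$ large. Thus
$$|\partial^mg|\le C_mt^{-m/2}\qquad(m\ge1,\ 0<t<T). \tag{9}$$

### Step 2: the average almost solves the homogeneous flow

Let $q(t)=\int_Mg(t)$, which is a left-invariant metric, and let $u=g-q$. Then $u$ has mean zero and $|u|\le2\eta$.

By (7), $\operatorname{Ric}(\bar g)\ge-D^{-2}$. Under this bound, the Li–Yau estimate [LY] gives $\lambda_1\ge c(n)D^{-2}$. Therefore
$$\|u\|\le CD\|\partial u\|,\qquad |\mu|\,\|u\|\le C\varepsilon\|\partial u\|. \tag{10}$$

Now average (6) term by term.

* After an integration by parts, the first two terms contribute $O(\|\partial u\|^2)$.
* The third term has mean zero when its coefficients are frozen at $q$. It therefore contributes $O(|\mu|\|u\|\|\partial u\|)$.
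* By Taylor's formula and $\int u=0$, the last term has mean $\mathcal R(q)+O(|\mu|^2\|u\|^2)$.

By (10),
$$|q'-\mathcal R(q)|\le C\|\partial u\|^2. \tag{11}$$

Next pair (6) with $u$ and integrate by parts. Since $u$ is $L^2$-orthogonal to the constants $q'$ and $\mathcal R(q)$, (10) gives
$$\frac d{dt}\|u\|^2\le-(2-C\eta-C\varepsilon)\|\partial u\|^2\le-\|\partial u\|^2. \tag{12}$$

### Step 3: long-time existence

By (11) and (12), the defect of $q$ has integral at most $C\varepsilon^2$ over $[0,T)$. Lemma 1 then gives $d(q,\bar g)\le C\varepsilon$.

For $t\ge1$, (7) and (9) give $|u|\le D\sup|\partial g|\le C\varepsilon$. Together with (8), this shows that $|z|\le C\varepsilon<\eta/2$ on $[0,T)$. If $T$ were finite, (9) would extend the solution past $T$ with $|z|<\eta$. Hence $T=\infty$.

### Step 4: decay

Call a quantity *negligible* if, in each $C^m(\bar g_0)$ norm, it is $O(e^{-ct^{2\delta}})$ for some $c>0$. Constants may now depend on the solution.

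By (7), (10) and (12),
$$(\|u\|^2)'\le-c(1+t)^{2\delta-1}\|u\|^2,$$
so $\|u\|$ is negligible.

Since $|\operatorname{Ric}(\bar g)|\le C/(1+t)$, the metrics $\bar g(t)$ and $\bar g_0$ are comparable up to a power of $1+t$. By (9), all $C^m(\bar g_0)$ norms of $g$ and $u$ grow at most polynomially. Interpolation on the fixed manifold $(M,\bar g_0)$ shows that $u$ is negligible. Hence so are $W(g)=W(g)-W(q)$ and, by (11), the defect $e(t)$ of $q$.

### Step 5: the limiting flow and the diffeomorphism

Let $\hat g_i$ be the left-invariant Ricci flow with $\hat g_i(i)=q(i)$, run backwards from time $i$. Put $d=d(\hat g_i,q)$. While $d\le1$, inequality (2) and $|\mu|^2\le C/t$ give $-d'\le Cd/t+e$ almost everywhere. Thus
$$d(t)\le\int_t^\infty(\tau/t)^Ce(\tau)\,d\tau.$$
The right side is negligible and independent of $i$. It is less than $1$ for $t\ge T_1$, say. So $\hat g_i$ exists on $[T_1,i]$ and obeys this bound there.

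A subsequence of $\hat g_i(T_1)$ converges. The Ricci flow $\hat g$ starting from the limit at time $T_1$ obeys the same bound. Hence $g-\hat g$ is negligible.

The Ricci flow of $g_0$ is $\psi_t^*g(t)$, where $\psi_t$ is the flow of $-W$. Since $W$ is negligible, $\psi_t$ converges smoothly to a diffeomorphism $\psi_\infty$, with negligible error. Put $\varphi=\psi_\infty^{-1}$. Then $\varphi^*\psi_t^*g-\hat g$ is negligible. Passing to $C^m(\hat g(t))$ norms costs only powers of $t$, which gives the bound $O(e^{-t^\delta})$.

### Step 6: the collapsed limit

The lattice $\Gamma$ defines a rational form of $\mathfrak n$. Apply Theorem A to $\hat g$ with $\mathbb F=\mathbb Q$. Put $\rho=\ell^{a^*/2}$ and
$$\mathfrak k=\bigoplus_{a\ne a^*}\mathfrak n_a=\{X:|X|_{\hat g(t)}=o(\rho)\}.$$
Since $a_1^*<1$, all $X,Y\in\mathfrak n$ satisfy
$$|[X,Y]|_{\hat g(t)}\le Ct^{-1/2}\rho^2=o(\rho).$$
So $\mathfrak k$ is a rational ideal containing $[\mathfrak n,\mathfrak n]$. It defines a fibration of $M$ over a torus $\mathbb T$ with Lie algebra $\mathfrak n/\mathfrak k\cong\mathfrak n_{a^*}$.

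For the metric $\rho^{-2}\bigoplus\ell^aq_a$, this fibration is a Riemannian submersion onto the fixed flat torus $(\mathbb T,q_{a^*})$. Its fibre diameters tend to zero uniformly. By (1), $\rho^{-1}d_{\hat g(t)}$ converges uniformly to the pullback of $d_{\mathbb T}$. The same then holds for the pullback by $\varphi$ of the Ricci flow of $g_0$. This proves the remaining assertions. ∎

## 6. Proof of Corollary C

We use the almost flat manifold theorem in its metric form: [Gr, Ru], together with the smoothing and averaging of [CFG, §§1, 3, 4] for base a point.

> Given $n$ and $\eta>0$, there are $d_0,\Lambda>0$ with the following property. A closed $n$-manifold $(M,g)$ with $|\sec|\le1$ and diameter at most $d_0$ is the quotient of a nilmanifold $\hat M$ by a group $F$ of affine diffeomorphisms, with $|F|\le C(n)$. Moreover, $\hat M$ carries a left-invariant metric $\bar g$ with $|g-\bar g|_{\bar g}\le\eta$ and $|\sec_{\bar g}|\le\Lambda$.

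For (1), scale so that $|\sec|\le1$ and $\operatorname{diam}^2\le\varepsilon'$, and take $\eta=\varepsilon$. Since $\operatorname{diam}\hat M\le2|F|\operatorname{diam}M$, Theorem B applies on $\hat M$ once $\varepsilon'$ is small.

Affine maps preserve $\nabla^0$, the Haar probability measure and the space of left-invariant fields. Hence $g,q,\hat g,\psi_t$ and $\mathfrak k$ in §5 are $F$-equivariant. The conclusions descend to $M$, with limit $\mathbb T/F$.

For (2), Bamler [Ba, Corollary 1.2] gives $|\sec|=O(1/t)$, and Lott [Lo, Theorem 1.1(2)] gives $\operatorname{diam}=o(\sqrt t)$. So (1) applies at a late time. The group $N$ is the Heisenberg group, whose exponents are $\frac13,\frac13,-\frac13$ [P]. ∎

## 7. Examples and proof of Theorem D

Suppose $\mathfrak n$ has a stably Ricci-diagonal basis. To each nonzero structure constant $\mu_{ij}^l$ attach the *weight* $\alpha=E_{ll}-E_{ii}-E_{jj}$. We pair diagonal matrices by the trace form.

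**Lemma 5.** *Suppose the weights are partitioned into nonempty sets $R_1,\dots,R_k$, and diagonal matrices $A_1,\dots,A_k$ satisfy:*

*(a) for $\alpha\in R_j$, $\langle\alpha,A_i\rangle=1$ if $i\le j$, and $\langle\alpha,A_i\rangle=0$ if $i>j$;*

*(b) $A_j\in\sum_{\alpha\in R_j}\mathbb R_{>0}\,\alpha+\operatorname{span}(R_1\cup\dots\cup R_{j-1})$.*

*Then the exponents in Theorem A are the joint eigenvalues of $(-A_1,\dots,-A_k)$.*

*Proof.* Write $\mu=w_1+\dots+w_k$ according to the partition. Let $T_j$ be the diagonal torus whose Lie algebra $\mathfrak t_j$ is the annihilator of $R_1\cup\dots\cup R_{j-1}$. Let $S_j$ be the span of the basic brackets belonging to $R_j\cup\dots\cup R_k$. By (a), $A_j$ lies in $\mathfrak t_j$ and acts on $S_j$ as the identity.

By (b), for any Euclidean structure on $(T_j,S_j)$ and all $X\in\mathfrak t_j$,
$$|e^Xw_j|^2-\langle A_j,X\rangle=\sum_{\alpha\in R_j}\big(b_\alpha e^{2\langle\alpha,X\rangle}-c_\alpha\langle\alpha,X\rangle\big)$$
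with $b_\alpha,c_\alpha>0$. This function attains its minimum, and rebasing at a minimum gives $m(w_j)=A_j/2$. So $(A_j,w_j)$ is critical, with $H=T_{j+1}$.

By Proposition 2 and descending induction on $j$, the curve $\prod_j\ell_j^{-A_j/2}$ is a gauge for $(T_1,S_1,\mu)$. Its trajectories include the diagonal Ricci flows. Now use (5). ∎

### Payne's seven-dimensional example

Consider the algebra from [P, Example 5.2] with
$$[x_1,x_i]=x_{i+1}\quad(2\le i\le6),\qquad [x_2,x_i]=x_{i+2}\quad(3\le i\le5).$$
Let $R_2$ consist of the weight of $[x_1,x_2]=x_3$, and let $R_1$ contain the other seven weights. Put
$$A_1=\tfrac15\operatorname{diag}(-4,-3,-2,-1,0,1,2),\qquad A_2=\tfrac1{28}\operatorname{diag}(-5,-10,13,8,3,-2,-7).$$

Condition (a) is immediate, and $A_1=\frac15\sum_{R_1}\alpha$. The space $\mathfrak t_2$ is spanned by $A_2$ and $\operatorname{diag}(1,\dots,7)$. Both $A_2$ and the weight in $R_2$ pair positively with the first matrix and trivially with the second. So (b) holds.

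Compact quotients therefore collapse to a circle after normalizing the diameter, and
$$\operatorname{diam}\sim C\,t^{2/5}(\log t)^{5/56}.$$

### Proof of Theorem D

We encode a doubling construction for quivers from [HKKP] in a Lie algebra. Let $p=2^k+3$. There are $2^k-1$ pairs $(j,\omega)$ with $1\le j\le k$ and $\omega\in\{0,1\}^{k-j}$. Assign them distinct labels $c=c(j,\omega)\in\mathbb Z/p$.

Take a basis $X_{i,x},Y_{i,y},Z_z$, where $i\in\{0,1\}^k$ and $x,y,z\in\mathbb Z/p$. The nonzero brackets, grouped by their weight sets, are
$$R_1:\quad[X_{i,x},Y_{i,y}]=Z_{x+y}\qquad(x\ne y),$$
$$R_{j+1}:\quad[X_{0^j\omega,\,c},\,Y_{1^j\omega,\,c}]=Z_{2c}\qquad(c=c(j,\omega)).$$
Here $0^j\omega$ is the word of $j$ zeros followed by $\omega$, and similarly for $1^j\omega$.

This is a rational two-step nilpotent algebra, so $N$ has a lattice. Any two of the relations share at most one basis vector. Hence the basis is stably Ricci-diagonal [P, Remark 2.2].

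Put $\kappa=1/(2^k+2)$, and define diagonal matrices by the following eigenvalues.

| | $X_{i,x}$ | $Y_{i,y}$ | $Z_z$ |
|---|---|---|---|
| $A_1$ | $-\kappa$ | $-\kappa$ | $2^k\kappa$ |
| $A_{j+1}$ | $i_j-\frac12$ | $\frac12-i_j$ | $0$ |

Condition (a) follows by substitution. Since $p$ is odd, $A_1=\frac{\kappa}{p-1}\sum_{R_1}\alpha$, which is (b) for $A_1$.

To find $\mathfrak t_2$, suppose that real functions on $\mathbb Z/p$ satisfy $f(x)+g(y)=h(x+y)$ for all $x\ne y$. We claim they are constant. Subtract constants so that $\sum f=\sum g=0$. Summing the relations gives $\sum h=0$. Write
$$f(x)+g(y)-h(x+y)=\phi(x)\delta_{xy}.$$
Summing along rows, columns and the lines $x+y=2c$ gives
$$pf(c)=pg(c)=-ph(2c)=\phi(c).$$
Hence $p\phi=3\phi$. As $p>3$, we get $\phi=0$, and so $f=g=h=0$.

It follows that any $B\in\mathfrak t_2$ has eigenvalues $f_i$, $\ \theta-f_i$ and $\theta$ on $X_{i,x}$, $Y_{i,y}$ and $Z_z$ respectively, for some numbers $f_i,\theta$. The weight indexed by $(j,\omega)$ takes the value $f_{1^j\omega}-f_{0^j\omega}$ on $B$.

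If $B\in\mathfrak t_{j+1}$, then by induction $f_i$ does not depend on $i_1,\dots,i_{j-1}$. Therefore
$$\langle A_{j+1},B\rangle=2p\sum_i(i_j-\tfrac12)f_i=2^{j-1}p\sum_{\alpha\in R_{j+1}}\langle\alpha,B\rangle.$$
This is (b) for $A_{j+1}$.

By Lemma 5, $a^*=(\kappa,\frac12,\dots,\frac12)$. Theorem B gives the stated diameter asymptotics. ∎
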